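# Gomory-Hu Trees in Graph Streams and the $n\sqrt w$ Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to lower-order factors, the space that a multi-pass streaming algorithm needs to find all minimum $s,t$-cuts of value at most $w$ in an $n$-node undirected graph. Nagamochi-Ibaraki sparsification uses $\tilde O(nw)$ bits. The friendly cut sparsifiers of Abboud, Krauthgamer, and Trabelsi [SODA 2022] have only $\tilde O(n\sqrt w)$ edges, but require the graph to be simple. We give a deterministic algorithm that works for arbitrary integer weights and computes a $w$-partial Gomory-Hu tree in $O(\log w)$ passes and $\tilde O(n\sqrt w)$ bits.

We then show that this bound is almost optimal. For every $\varepsilon>0$ there is $\gamma>0$ such that randomized algorithms with $w^\gamma$ passes need $nw^{1/2-\varepsilon}$ bits, already for one pair $s,t$. This holds for $\operatorname{polylog} n\le w\le n^2$, and for simple graphs when $w\le n$. In particular, minimum $s,t$-cut and Gomory-Hu tree in simple graphs have space complexity $n^{3/2\pm o(1)}$ for every number of passes between $2$ and $n^{o(1)}$. The two-pass algorithm of Kenneth-Mordoch and Krauthgamer [STOC 2026] is therefore almost optimal.

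## 1 Introduction

How much of a graph must one remember in order to find its minimum cuts exactly? The streaming model makes this sparsification question precise. The edges of an undirected graph $G=(V,E)$ on $n$ nodes arrive in an arbitrary order, each once and with a positive integer weight, and the algorithm may read the sequence several times. We count passes and bits of memory, and do not restrict local computation.

Throughout, $\delta(S)$ is the weight of the cut $(S,V\setminus S)$ and $\lambda(s,t)$ is the minimum $s,t$-cut value. A graph is *simple* if all its weights are $1$. The notation $\tilde O$ hides factors polylogarithmic in $n$.

The output itself is small, since Gomory and Hu [GH61] showed that one tree encodes a minimum cut for every pair of nodes. We use a version with a threshold [BHKP07].

**Definition 1.1 (Partial Gomory-Hu Tree).** A *$w$-partial Gomory-Hu tree* is a weighted tree whose nodes are the classes of the relation $\lambda(s,t)>w$. For $s,t$ in different classes, a lightest edge on the tree path between them must have weight $\lambda(s,t)$ and induce a minimum $s,t$-cut of $G$.

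For a simple graph, $w=n$ gives the full Gomory-Hu tree. The baseline for computing partial trees is the following classical result.

**Theorem 1.2 (Nagamochi and Ibaraki [NI92]).** Every graph has a subgraph of total weight $O(nw)$ that preserves $\min\{\delta(S),w+1\}$ for all cuts $S$.

This subgraph is a union of forests and can be built in one pass with $\tilde O(nw)$ bits. For $w=n$ nothing is saved, and one pass indeed requires $\Omega(n^2)$ bits [Zel11].

Abboud, Krauthgamer, and Trabelsi [AKT22] found a way below $nw$. They call a cut *friendly* if every node keeps a constant fraction of its edges on its own side. They contract a simple graph to $\tilde O(n\sqrt w)$ edges while preserving all friendly cuts of value at most $w$. Their goal was a faster sequential algorithm, and almost-linear time has since been achieved by other means [ALPS23]. In streaming, their sparsifier underlies the state of the art: Kenneth-Mordoch and Krauthgamer [KK26] used it to solve all-pairs minimum cut in simple graphs with two passes and $\tilde O(n^{3/2})$ bits.

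**Is $n\sqrt w$ the right bound?** There are two reasons for doubt. First, the argument of [AKT22] depends on simplicity, and that paper asks whether $nw$ can be beaten without it. For all pairs in weighted graphs, we know of no algorithm with polylogarithmically many passes that beats $\tilde O(nw)$.

Second, for simple graphs the bound might be far too large. If only one friendly *minimum* cut per pair is needed, then $O(n\log n)$ edges suffice [AKT22]. We are not aware of any lower bound polynomially above $n$ for simple graphs, even for two passes.

We resolve both issues, and the answer is $n\sqrt w$ in both settings.

### 1.1 Beyond Simple Graphs

Our first result removes the assumption of simplicity. It is proved in Section 2.

**Theorem 1.3 (Partial Trees of Weighted Graphs).** For $2\le w\le n^2$, a deterministic streaming algorithm computes a $w$-partial Gomory-Hu tree of a graph with positive integer weights in $O(\log w)$ passes and $\tilde O(n\sqrt w)$ bits. More generally, for every $\alpha\ge8$, it suffices to use $O(1+\log w/\log\alpha)$ passes and $\tilde O(\alpha n\sqrt w)$ bits.

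In particular, $O(1/\varepsilon)$ passes suffice for space $\tilde O(nw^{1/2+\varepsilon})$.

As in [AKT22], we form clusters from which a small cut can separate only about $\sqrt w$ nodes. In a simple graph, friendliness forbids separating a node that has most of its many edges inside its cluster. With weights, a few heavy edges can pull a whole group of such nodes across the cut. The cut value then depends on the edges inside the group.

We therefore search for these groups adaptively. We represent the unknown edges of a cluster by a star, following [KK26]. Each pass retrieves the edges at the nodes whose star edges are needed to connect different clusters. This shrinks the groups geometrically, for all minimum cuts between clusters at once. The remaining minimum cuts can be confined to laminar families, and one more pass handles them.

### 1.2 The Limits of Multi-Pass Sparsification

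Our second result shows that randomization, simplicity and many more passes do not improve the exponent, even for a single pair.

**Theorem 1.4 (Optimality of $n\sqrt w$).** For every $\varepsilon\in(0,1/2)$ there are $\gamma,c>0$ such that the following holds for all sufficiently large $n$ and all $(\log n)^c\le w\le n^2$. Suppose a randomized algorithm makes at most $w^\gamma$ passes and computes $\lambda(s,t)$ with probability at least $2/3$, for a fixed pair $s,t$ that is promised to have $\lambda(s,t)\le w$. Then it uses at least $nw^{1/2-\varepsilon}$ bits. If $w\le n$, this holds even for simple graphs with $O(n\sqrt w)$ edges.

Taking $w=n$ and using the algorithm of [KK26] gives the following.

**Corollary 1.5 (Simple Graphs).** For every number of passes $2\le p\le n^{o(1)}$, the randomized space complexity of minimum $s,t$-cut, and of Gomory-Hu tree, in simple graphs is $n^{3/2\pm o(1)}$. With $\tilde O(n)$ space, both problems require $n^{\Omega(1)}$ passes.

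The proof of Theorem 1.4 goes through communication complexity, so it also applies to algorithms that access the graph by querying cut values.

**Corollary 1.6 (Cut Queries).** For every $\varepsilon\in(0,1/2)$, a randomized algorithm that computes $\lambda(s,t)$ in simple graphs with $n^{3/2-\varepsilon}$ cut queries needs $n^{\Omega_\varepsilon(1)}$ rounds of adaptivity.

It was conjectured in [KK26] that $\tilde\Omega(n^{3/2})$ cut queries are necessary. Corollary 1.6 confirms this, up to a factor $n^{o(1)}$, for algorithms with $n^{o(1)}$ rounds. It says nothing about unlimited adaptivity.

The lower bound has three steps. Section 3 defines an addressing problem for which many independent copies are hard to solve in few rounds. Section 4 encodes one copy, of size $N^{2-\varepsilon}$, as reachability on $N$ nodes. Section 5 places $\Theta(n/N)$ such directed graphs in series inside one undirected graph, whose minimum cut is $\Theta(N^2)$. Setting $N\approx\sqrt w$ gives a bound of about $(n/N)\cdot N^2=n\sqrt w$.

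### 1.3 Related Work

The first subquadratic streaming algorithm for minimum $s,t$-cut in simple graphs used two passes and $\tilde O(n^{5/3})$ bits [RSW18]. Global minimum cut is easier: $\tilde O(n)$ bits suffice with two passes in simple graphs [RSW18] and with $O(\log n)$ passes in weighted graphs [MN20].

For weighted minimum $s,t$-cut, Assadi, Chen, and Khanna [ACK19] proved that $p$ passes require $\Omega(n^2/p^5)$ bits; see [AGL+24] for an improvement. These instances have weights exponential in $p$. Flows can be computed in subquadratic space if polynomially many passes are allowed [BSW26].

For directed reachability, $\tilde O(n)$ space requires $\Omega(\log n/\log\log n)$ passes [GO16], and $n^{1/3+o(1)}$ passes suffice [HLMT26]. Space $n^{2-o(1)}$ is necessary for two passes [AR20] and for $o(\sqrt{\log n})$ passes [CKP+21]. Reachability is an intermediate step in our proof, but these bounds do not suffice for it. We need polynomially many passes, and we need hardness to add up over independent instances (see [CCLT26] on this difficulty).

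Several ingredients of the lower bound have precedents. Forcing straight paths by convexity goes back to Behrend [Beh46] and Hesse [Hes03]. Hiding which part of a dense graph matters is central to [AR20, CKP+21]. Our three-part recursion resembles the construction for parametric shortest paths in [MS01]. The replacement of an arc by three undirected edges is standard [Mad11], and a long chain of dense layers is the usual example of a flow with $n^{3/2}$ edges [KL98].

## 2 Partial Gomory-Hu Trees in $\tilde O(n\sqrt w)$ Space

This section proves Theorem 1.3. After the preliminaries, we show that few edges at the terminals are needed to keep a set of terminals well connected. We then describe the algorithm and analyze it.

### 2.1 Preliminaries

Two cuts $S,B$ divide the nodes into four *corners*. For the two pairs of opposite corners, the usual uncrossing inequalities state that
$$\delta(Q)+\delta(Q')\le\delta(S)+\delta(B).\tag{1}$$
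A cut *splits* a set if the set has nodes on both of its sides.

We use Gomory-Hu trees for a set of terminals [GH61]. Such a tree has the terminals as its nodes, and every other node is assigned to a terminal. Each tree edge $xy$ induces a minimum $x,y$-cut. The connectivity of two terminals is the smallest cut value on their tree path.

We also need a rough cut sparsifier. It is obtained by applying merge-and-reduce to the sparsifiers of [BSS12]; see [McG14].

**Theorem 2.1 ([BSS12, McG14]).** For polynomially bounded weights, one deterministic pass with $\tilde O(n)$ bits computes a graph $\tilde G$ with $\delta_G(S)\le\delta_{\tilde G}(S)\le2\delta_G(S)$ for all $S$.

### 2.2 Few Edges at the Terminals

**Lemma 2.2.** Let $U$ be a graph with integer weights and $q$ pairwise non-adjacent terminals. The weights of the edges at the terminals can be lowered to nonnegative integers of total at most $3qw$, so that every two terminals $x,y$ still have connectivity at least $\min\{w,\lambda_U(x,y)\}$.

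*Proof.* View weights as parallel edges. Delete edges at terminals one at a time, as long as the requirement is maintained, and call the result $U'$. Merge each class of terminals that are pairwise $(w+1)$-connected in $U'$, and call the result $U''$. Every cut of value at most $w$ in $U'$ is also a cut of $U''$.

Take a Gomory-Hu tree of $U''$ for its terminals. All tree cuts have value at most $w$. Mark every edge that crosses a tree cut, which is at most $qw$ edges.

For a terminal $x$ and a tree neighbor $y$, let $V_{xy}$ be the side of their tree cut that contains $y$. Form $U_x$ by contracting each of the sets $V_{xy}$ to a node. Since the tree cut is a minimum $x,y$-cut, $U_x$ contains edge-disjoint simple paths from the node $V_{xy}$ to $x$, one starting with each edge of that cut. Mark the last edge of each path. Over all ordered pairs $(x,y)$, this marks at most $2qw$ more edges.

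Now delete all unmarked edges at terminals. The paths just chosen survive, because all terminals other than $x$ lie in contracted nodes of $U_x$. We claim that the edges of the tree cut $xy$ can be continued to $x$ by edge-disjoint paths inside the side of $x$.

Use induction on the number of terminals on that side. Start with the paths in $U_x$. When one of them passes through another contracted node $V_{xz}$, it enters and leaves by two edges of the tree cut $xz$. Join these two edges through $z$, using their paths from the induction hypothesis. Each cut edge is used at most once, so the paths stay edge-disjoint. This proves the claim.

Applying the claim to both sides of a tree cut shows that its two terminals keep their connectivity. Hence so do all pairs of terminals of $U''$.

Suppose some edge $e$ at a terminal is unmarked. By the minimality of $U'$, deleting $e$ makes some cut smaller than the requirement of two terminals that it separates. This cut has value at most $w$ in $U'$, so it is a cut of $U''$. That contradicts the previous paragraph. Thus every edge at a terminal of $U'$ is marked. ∎

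### 2.3 The Algorithm

Reduce every weight above $w+1$ to $w+1$, which does not affect the partial tree. Call a cut *small* if its value in $G$ is at most $w$. Set $k=\lceil\sqrt w\rceil$ and $\Delta=\alpha k$, where we may assume that $\alpha$ is an integer.

**Step 1: Clusters.** In the first pass, compute $\tilde G$ by Theorem 2.1. Start with the single cluster $V$. While some cut $S$ with $\delta_{\tilde G}(S)\le2w$ has more than $k$ nodes of some cluster on each side, split that cluster along $S$.

There are at most $n/k$ splits, and each separates edges of weight at most $2w$ in $G$. So the edges between clusters have total weight at most $2n\sqrt w$. At the end,
$$\min\{|C\cap S|,|C\setminus S|\}\le k\qquad\text{for every cluster $C$ and small cut $S$.}\tag{2}$$
The clusters never change again.

**Step 2: Peeling.** The algorithm keeps a graph $H$ of *stored* edges. In the second pass it stores all edges between clusters.

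Write the weights of the other edges in binary. This divides them into $O(\log w)$ *layers*, where layer $j$ has no parallel edges and all its edges have weight $2^j$. An edge of a layer is *pending* until it is stored. Thus $G$ is always the sum of $H$ and the pending edges.

In the same pass, compute for each node and layer the number of pending neighbors. Also compute the first $\Delta$ power sums of their names, modulo a prime between $n+1$ and $2n$. Update these values whenever an edge is stored. If there are at most $\Delta$ pending neighbors, Newton's identities recover them without another pass, as in [BMN+11]. To *peel* means to recover and store such edges until every node has, in every layer, either no pending neighbors or more than $\Delta$.

Let $r(v)$ be the pending weight at $v$, and let $r(X)=\sum_{v\in X}r(v)$. Let $R(v,X)$ be the pending weight between $v$ and $X$, and let $R[X]$ be the pending weight inside $X$. The *core* of a cluster $C$ is $C^\circ=\{v\in C:r(v)>0\}$. The cluster is *live* if its core is nonempty.

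Now peel. After any peeling, every nonempty core has more than $\Delta$ nodes, and each $v\in C^\circ$ satisfies
$$r(v)>\Delta,\qquad\text{and}\qquad R(v,X)\le r(v)/\alpha\quad\text{whenever } |X\cap C|\le k.\tag{3}$$

At any time, the *star graph* $U$ consists of $H$ and a new *hub* $z_C$ for each live cluster $C$. The hub is joined to each $v\in C^\circ$ by an edge of weight $r(v)$.

**Step 3: Cuts between clusters.** Repeat the following $\lceil\log(4w)/\log(\alpha/2)\rceil$ times.

1. Apply Lemma 2.2 to the current $U$, with the hubs as terminals. Let $\ell(v)\le r(v)$ be the lowered weight of the star edge at $v$.
2. In one pass, store all pending edges at the core nodes with $\ell(v)\ge r(v)/2$.
3. Peel.

**Step 4: The remaining cuts.** Group the live clusters into *classes* by the relation $\lambda_U(z_C,z_D)>w$. Fix a class $\mathcal K$ and let $V_{\mathcal K}$ be the union of its clusters. Call $Y\subseteq V$ *admissible* if it splits no core of a cluster outside $\mathcal K$, and define
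$$F(Y)=\delta_H(Y)+\tfrac12\,r(Y\cap V_{\mathcal K}).$$
On admissible sets, $F$ is the cut function of a graph in which the other cores are contracted and a sink is added outside $Y$. For each $s\in V$, let $Y_s$ be the inclusion-minimal minimizer of $F$ among admissible sets containing $s$.

The sets $Y_s$ form a laminar family. Indeed, (1) and minimality give $Y_s\subseteq Y_u$ if $s\in Y_u$, and give $Y_s\cap Y_u=\emptyset$ if $s\notin Y_u$ and $u\notin Y_s$.

In one last pass, for all classes together, store every pending edge whose endpoints both lie in one set $Y_s\cap V_{\mathcal K}$ with $F(Y_s)\le w$.

**Output.** Compute a Gomory-Hu tree of the final star graph for the terminal set $V$. Contract the tree edges of weight greater than $w$.

### 2.4 Analysis

*Proof of Theorem 1.3.* The number of passes is as claimed. For the space bound, we count the stored edges inside clusters.

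- Each node is peeled at most once in each layer, so peeling stores $O(n\Delta\log w)$ edges in total.
- There are $q\le n/\Delta$ hubs, so an iteration of Step 3 retrieves at most $2\sum_v\ell(v)\le6qw\le n\sqrt w$ edges.
- If $F(Y_s)\le w$, then by (3) the set $Y_s\cap V_{\mathcal K}$ has at most $2w/\Delta\le k$ core nodes. The maximal such sets are disjoint, so Step 4 stores at most $nk$ edges per layer.

The power sums take $\tilde O(n\Delta)$ bits. The total is therefore $\tilde O(\alpha n\sqrt w)$ bits.

For correctness, consider a cut $\hat S$ of $U$ and let $S=\hat S\cap V$. Let $X$ be the set of core nodes that $\hat S$ separates from their hubs. Pending edges stay inside clusters, so
$$\delta_U(\hat S)=\delta_H(S)+r(X),\qquad\delta_G(S)=\delta_H(S)+r(X)-2R[X].\tag{4}$$
Thus $U$ never underestimates a cut, and it is exact when no pending edge lies inside $X$.

Say that $S$ *holds* a cluster if it contains more than half of its nodes. Let $\lambda^*(C,D)$ be the minimum of $\delta_G(S)$ over all $S$ that hold $C$ and whose complement holds $D$. This value does not change during the algorithm.

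**Claim 2.3.** After peeling, if $\lambda_U(z_C,z_D)\le w$ then $\lambda^*(C,D)\le\lambda_U(z_C,z_D)$.

*Proof.* Take a minimum $z_C,z_D$-cut $\hat S$. By (4), $S$ is small. Suppose a hub lies on a side with at most $k$ nodes of its cluster. Then its star contributes more than $(\Delta-k)\Delta>w$ to the cut, which is impossible. By (2), each hub therefore lies with the majority of its cluster, and the claim follows from (4). ∎

The next claim is the main point of the iterations.

**Claim 2.4.** Suppose $C,D$ are live after Step 3, and the cut $B$ attains $\lambda^*(C,D)\le w$. Then, after Step 3, $B$ splits no core.

*Proof.* Consider the start of an iteration. Extend $B$ to $U$ by placing each hub with the majority of its cluster, and define $X$ as in (4). By (2) and (3), $2R[X]\le r(X)/\alpha$. Hence
$$\delta_G(B)\ge\delta_H(B)+(1-1/\alpha)\,r(X),$$
and in particular $r(X)\le2w$. On the other hand, Lemma 2.2 and Claim 2.3 give
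$$\delta_H(B)+\ell(X)\ge\min\{w,\lambda_U(z_C,z_D)\}\ge\lambda^*(C,D)=\delta_G(B).$$
Together these imply $r(X)-\ell(X)\le r(X)/\alpha$.

A node of $X$ can stay in its core only if $\ell(v)<r(v)/2$. The total pending weight at such nodes is at most $2r(X)/\alpha$. Pending weights only decrease, so each iteration multiplies $r(X)$ by at most $2/\alpha$. At the end $r(X)<1$, and so $X$ is empty. ∎

By Claims 2.3 and 2.4 and equation (4), two live clusters are in different classes exactly when $\lambda^*(C,D)\le w$. So every small cut places the majorities of all clusters of a class on the same side.

Unless stated otherwise, $H$, the cores and the pending weights now refer to the start of Step 4.

**Claim 2.5.** If $\lambda_G(s,t)\le w$, then some minimum $s,t$-cut splits cores from at most one class.

*Proof.* Choose a minimum $s,t$-cut $S$ that splits as few cores as possible. Suppose it splits $C^\circ$ and $D^\circ$, where $\lambda^*(C,D)\le w$. Let $B$ attain $\lambda^*(C,D)$.

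By Claim 2.4, $B$ splits no core. So each corner of $S$ and $B$ splits only cores that $S$ splits, and is disjoint from $C^\circ$ or from $D^\circ$. Hence no corner is a minimum $s,t$-cut, and neither is $B$.

By (2), each of $C,D$ has all but at most $2k$ of its nodes in one corner, and that corner holds it. We cannot have both that $B$ separates $s$ from $t$ and that $S$ separates the majorities of $C$ and $D$. In that case $\delta(B)\le\delta(S)$, and $B$ would be a minimum $s,t$-cut.

So either $s,t$ occupy both corners on one side of $B$, or $C,D$ occupy both corners on one side of $S$. In either case there are opposite corners $Q,Q'$ such that $Q$ contains $s$ or $t$, and $Q'$ holds $C$ or $D$. Then $\delta(Q')\ge\delta(B)$, and (1) gives $\delta(Q)\le\delta(S)$. Thus $Q$ is a minimum $s,t$-cut, a contradiction. ∎

**Claim 2.6.** If $\lambda_G(s,t)\le w$, then the final star graph has $\lambda_U(s,t)=\lambda_G(s,t)$.

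*Proof.* Take the cut $S$ from Claim 2.5. If it splits no core, place every hub with its core and apply (4).

Otherwise $S$ is admissible for the class $\mathcal K$ whose cores it splits. By exchanging $s$ and $t$ if needed, assume that $s\in S$ and $|S\cap C|\le k$ for all $C\in\mathcal K$. For admissible $Y\subseteq S$ we have $\delta_G(Y)=F(Y)+g(Y)$, where
$$g(Y)=\tfrac12\,r(Y\cap V_{\mathcal K})-2R[Y\cap V_{\mathcal K}].$$
Adding a node $v\in S\cap V_{\mathcal K}$ to any $Y\subseteq S$ changes $g$ by $r(v)/2-2R(v,Y)$. This is nonnegative by (3). So $g$ is nonnegative and monotone on the subsets of $S$. In particular, $F(Y_s)\le F(S)\le w$.

Let $S'=S\cap Y_s$. By submodularity and the choice of $Y_s$,
$$F(S')\le F(S)+F(Y_s)-F(S\cup Y_s)\le F(S).$$
Also $g(S')\le g(S)$. Hence $S'$ is a minimum $s,t$-cut of $G$.

After Step 4, no pending edge lies inside $S'\cap V_{\mathcal K}$. Place the hubs of $\mathcal K$ outside $S'$, and all other hubs with their cores. By (4), this cut has the same value in $U$ as $S'$ has in $G$. ∎

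By (4) and Claim 2.6, $\lambda_U(s,t)>w$ exactly when $\lambda_G(s,t)>w$. For every other pair, a minimum cut of $U$ restricts to a minimum cut of $G$ with the same value. The output is thus a $w$-partial Gomory-Hu tree. ∎

## 3 Recursive Addressing

We turn to the lower bound, and use fresh notation from here on. This section defines the hard problem and analyzes it in a model where the input is read in rounds of parallel queries.

Fix an alphabet $\Sigma$ of size $K=2^\kappa\ge2$, identified with $\{0,1\}^\kappa$. An *instance of height $0$* is one cell containing a symbol, and this symbol is its value. An *instance $Z$ of height $h$* consists of $K+1$ instances of height $h-1$: a *selector* $Z^*$, and one instance $Z^\sigma$ for each $\sigma\in\Sigma$. Its value is
$$\operatorname{val}(Z)=\operatorname{val}(Z^{\sigma})\qquad\text{for }\sigma=\operatorname{val}(Z^*).$$
The cells of $Z$ are indexed by the words in $(\Sigma\cup\{*\})^h$.

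The problem $\mathsf{Addr}_{h,T}$ receives $T$ instances of height $h$. It asks whether all their values have first bit $1$.

**Lemma 3.1.** Let $0<\eta\le1$. A randomized algorithm that solves $\mathsf{Addr}_{h,T}$ with error at most $0.4$ in fewer than $e^{\eta^2h/6}$ rounds must query at least $\frac{T}{100}(K^{1-\eta}/2)^h$ cells in the worst case.

The idea is that an algorithm can guess some parts of an address, at a cost of a factor $K$ in queries for each part. We show that progress is slow even if it guesses $(1-\eta)h$ parts for free.

*Proof.* Evaluating one instance reads $2^h$ *active* cells, one for each *label* $x\in\{0,1\}^h$. The address $a(x)$ has $*$ in position $i$ if $x_i=0$. If $x_i=1$, position $i$ holds the symbol in the active cell with label $x_1\cdots x_{i-1}01^{h-i}$. We call these labels the *predecessors* of $x$.

Different labels have different addresses, and predecessors come earlier in lexicographic order. The value of the instance is the symbol in the *output cell* $a(1^h)$. This symbol affects no address.

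Let $\beta=\lfloor(1-\eta)h\rfloor$ and $W_0=\emptyset$. Let $W_t$ be the set of labels with at most $\beta$ predecessors outside $W_{t-1}$. These sets increase with $t$ and eventually contain every label.

**Claim 3.2.** If $t<e^{\eta^2h/6}$, then $1^h\notin W_t$.

*Proof.* For a binary string $y$ of length at most $h$, let $\tau(y)$ be the first $t$ with $y1^{h-|y|}\in W_t$. Let $u_t(y)$ count the positions $i\le|y|$ with $y_i=1$ and $y_1\cdots y_{i-1}01^{h-i}\notin W_{t-1}$. Set $\rho=1-\eta/2$. We show by downward induction on $|y|$ that
$$\Phi(y):=\sum_{t=1}^{\tau(y)}\rho^{\,u_t(y)-\beta}\ \ge\ (2-\rho)^{h-|y|}.$$
If $|y|=h$, the term $t=\tau(y)$ is at least $1$. Otherwise,
$$\tau(y1)=\tau(y),\qquad u_t(y0)=u_t(y),\qquad u_t(y1)=u_t(y)+\mathbf 1[t\le\tau(y0)].$$
If $\tau(y0)\le\tau(y)$, these identities give $\Phi(y)=\Phi(y1)+(1-\rho)\Phi(y0)$. If not, they give $\Phi(y)=\Phi(y1)/\rho\ge(2-\rho)\Phi(y1)$. The induction step follows in both cases.

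For the empty string, all $u_t$ are zero. So the first $t$ with $1^h\in W_t$ is at least $(2-\rho)^h\rho^{(1-\eta)h}$. The natural logarithm of this number is
$$h\left(\ln(1-\eta^2/4)-\eta\ln(1-\eta/2)\right)\ge h\left(-\eta^2/3+\eta^2/2\right)=\eta^2h/6.\qquad∎$$

Call round $t$ of an algorithm *lucky* if it queries $a(x)$ for some $x\notin W_t$.

**Claim 3.3.** On a uniformly random instance, a deterministic algorithm with at most $q$ queries has a lucky round with probability at most $2^hqK^{-\beta-1}$.

*Proof.* Fix a label $x$ and an index $j\le q$. We bound the probability that the $j$-th query lies in the first lucky round $t$, equals $a(x)$, and has $x\notin W_t$.

Condition on all answers received before the round containing the $j$-th query. This determines $t$ and the queried address, and leaves the unread cells independent and uniform. If $x\notin W_t$, fix $\beta+1$ of its predecessors outside $W_{t-1}$. In the event under consideration, their cells are all unread, because no earlier round was lucky. Moreover, each of these cells contains a symbol prescribed by the queried address.

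Expose the active cells in lexicographic order of their labels. When we reach one of the chosen predecessors, its address is already determined. If that cell is unread, its symbol is uniform. So the probability is at most $K^{-\beta-1}$, and a union bound over $x$ and $j$ proves the claim. ∎

Now consider an algorithm for $\mathsf{Addr}_{h,T}$ with $q$ queries. Draw its input uniformly among those with answer yes, and draw an index $i$ uniformly. Flipping the first bit in the output cell of instance $i$ changes the answer to no. Since the error is at most $0.4$, the algorithm queries this cell with probability at least $0.2$.

By Markov's inequality, it makes more than $10q/T$ queries to instance $i$ with probability at most $0.1$. So with probability at least $0.1$, the output cell is among its first $10q/T$ queries to instance $i$. This event does not depend on the symbol in that cell. Its probability is therefore the same when instance $i$ is completely uniform.

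Fix $i$, the other instances and the random coins, and stop the algorithm after $10q/T$ queries to instance $i$. By Claim 3.2, the event requires a lucky round. By Claim 3.3, $0.1\le2^h(10q/T)K^{-\beta-1}$, which proves the lemma. ∎

To pass to communication, we split each input bit between two players. Alice and Bob each hold a $B$-bit string, and the bit is their inner product modulo $2$. We call this the *shared version* of a problem. The following is the inner-product case of the round-preserving lifting theorem of Chattopadhyay, Filmus, Koroth, Meir, and Pitassi.

**Theorem 3.4 ([CFK+21, Theorem 5.1]).** There is a constant $c_0$ such that the following holds for all sufficiently large $m$ and $B=\lceil c_0\log m\rceil$. Suppose the shared version of $f:\{0,1\}^m\to\{0,1\}$ has a public-coin protocol with $r$ rounds, $C$ bits and error $1/3$. Then $f$ has a randomized query algorithm with $r$ rounds, $O(C/B+1)$ queries in total and error $0.4$.

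## 4 From Addressing to Reachability

This section encodes a shared instance as a directed graph. The number of nodes will be close to the square root of the number of cells.

A path in this graph tracks a position in a grid and a counter. Each step adds its squared length to the counter, so straight paths are the cheapest. Each level of the recursion refines the grid by a constant factor. The key point is that the counter is *rounded up* when the path returns to a coarser grid. A slight deviation at a fine scale then costs a whole unit at the coarse scale. This lets all levels share one position and one counter, so each level multiplies the size by only a constant.

### 4.1 Preliminaries

Write $[Q]=\{0,\ldots,Q-1\}$, and let $\|\cdot\|$ be the Euclidean norm. Fix integers $d\ge2$ and $M\ge6d$, and set
$$L=4dM,\qquad\Lambda=(5L)^{d+2}.$$
For $o,o'\in[M]^d$, the integer $\|o\|^2+\|o'-o\|^2+\|o'\|^2$ is less than $3dM^2$. By the pigeonhole principle, there are an integer $E<L^2/4$ and a set $\Sigma$ of pairs such that
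$$\|o\|^2+\|o'-o\|^2+\|o'\|^2=E\qquad\text{for all }(o,o')\in\Sigma,\tag{5}$$
and $K=|\Sigma|=2^\kappa$ is a power of two with $M^{2d-3}\le K\le M^{2d}$. We use this $\Sigma$ as the alphabet.

A *test* is a shared instance $Z$ together with a public set $A\subseteq\Sigma$. It *passes* if $\operatorname{val}(Z)\in A$, and *fails* otherwise.

A *shared DAG* is a directed acyclic graph whose nodes and topological order do not depend on the inputs. Each pair of nodes is assigned in advance to one player, and that player's input alone determines whether it is an arc. Public arcs are assigned to Alice.

### 4.2 The Construction

Let $J=2\kappa B$ and $N_0=6KJ^{d+2}$.

**Lemma 4.1.** Let $Q,R\ge1$, and suppose a test of height $h$ is given for every pair $(a,b)\in[Q]^d\times[Q]^d$. There is a shared DAG with at most $N_0\Lambda^hQ^dR$ nodes, with entries $\mathrm{in}(a,c)$ and exits $\mathrm{out}(b,c')$ for $a,b\in[Q]^d$ and $c,c'\in[R]$, such that:

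1. If the test of $(a,b)$ passes and $c'=c+\|b-a\|^2$, then $\mathrm{in}(a,c)$ reaches $\mathrm{out}(b,c')$.
2. If $\mathrm{in}(a,c)$ reaches $\mathrm{out}(b,c')$, then $c'\ge c+\|b-a\|^2+\mathbf 1[\text{the test of }(a,b)\text{ fails}]$.

*Proof.* We use induction on $h$. Any arc with an endpoint outside the stated ranges is omitted.

**Height zero.** A test of height $0$ is computed by a branching program with $J$ layers and $2K$ states, in which the players own alternate layers. A state holds $\kappa$ partial inner products and one spare bit. Alice's layer writes her next bit into the spare bit. Bob's layer adds its product with his bit to the appropriate inner product. The last layer leads to a single accepting state if the resulting symbol is in $A$.

Create the nodes $(j,x,c,u)$, where $0\le j\le J$, $x\in[JQ]^d$, $c\in[JR]$ and $u$ is a state. Consider a pair $(a,b)$, and let $v=b-a$. For each transition $u\to u'$ in layer $j$ of its program, and each $c$, add the arc
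$$(j-1,\ Ja+(j-1)v,\ c,\ u)\ \to\ (j,\ Ja+jv,\ c+\|v\|^2,\ u').$$
Join $\mathrm{in}(a,c)$ to $(0,Ja,Jc,\text{start})$, and join $(J,Jb,c,\text{accept})$ to $\mathrm{out}(b,\lceil c/J\rceil)$. The size bound and property 1 are immediate.

A path from $\mathrm{in}(a,c)$ to $\mathrm{out}(b,c')$ takes steps $v_1,\ldots,v_J$ with sum $Jv$. Hence
$$Jc'\ge Jc+\sum_j\|v_j\|^2=Jc+J\|v\|^2+\sum_j\|v_j-v\|^2.$$
So $c'\ge c+\|v\|^2$, and equality forces every $v_j=v$. The layer, position and step of an arc determine the pair that created it. In the case of equality, the path is therefore an accepting run of the program of $(a,b)$. This proves property 2.

**The recursive graph.** Let $(Z_{ab},A_{ab})$ be the test of $(a,b)$, and define the equally spaced points
$$m_j=(5-j)a+jb,\qquad j=0,\ldots,5.$$
Any two consecutive points, together with their indices, determine $(a,b)$. We use the following graphs of height $h-1$.

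- For each $o\in[M]^d$, a graph $F_o$ with parameters $(5Q,5R)$. Its pair $(m_0,m_1)$ tests whether the first component of $\operatorname{val}(Z_{ab}^*)$ is $o$.
- One graph $P$ with parameters $(5LQ,5L^2R)$. For $\sigma=(o,o')\in\Sigma$, its pair $(Lm_2+o,\ Lm_3+o')$ receives the test $(Z_{ab}^\sigma,A_{ab})$.
- For each $o'\in[M]^d$, a graph $F'_{o'}$ with parameters $(5Q,5R)$. Its pair $(m_4,m_5)$ tests whether the second component of $\operatorname{val}(Z^*_{ab})$ is $o'$.

These assignments are made for all $(a,b)$, and no pair receives two tests. Every other pair receives a fixed test that always fails.

Add the following public arcs, for all values of the variables. Congruences are coordinatewise modulo $L$.
$$\begin{aligned}
\mathrm{in}(a,c)&\to F_o.\mathrm{in}(5a,5c),\\
F_o.\mathrm{out}(x,c)&\to P.\mathrm{in}\big(y,\ L^2c+\|y-Lx\|^2\big)&&\text{if }y\equiv o,\\
P.\mathrm{out}(y,c)&\to F'_{o'}.\mathrm{in}\big(x,\ \lceil(c+\|Lx-y\|^2-E)/L^2\rceil\big)&&\text{if }y\equiv o',\\
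F'_{o'}.\mathrm{out}(5b,c)&\to\mathrm{out}(b,\lceil c/5\rceil).
\end{aligned}$$
The number of nodes is at most
$$N_0\Lambda^{h-1}Q^dR\,\big(2+2\cdot5^{d+1}M^d+5^{d+1}L^{d+2}\big)\le N_0\Lambda^hQ^dR.$$

**Property 1.** Let $v=b-a$ and $(o,o')=\operatorname{val}(Z_{ab}^*)$. Go through $F_o$, $P$ and $F'_{o'}$ along the three pairs assigned above. All three tests pass.

The counter leaves $F_o$ with value $5c+\|v\|^2$. The next three steps, in the fine grid, are $Lv+o$, $Lv+o'-o$ and $Lv-o'$. By (5), their squared lengths sum to $3L^2\|v\|^2+E$. So the counter enters $F'_{o'}$ with value $5c+4\|v\|^2$ and leaves it with value $5c'$. The counters in $P$ are at most $5L^2c'+E<5L^2R$, so all values are in range.

**Property 2.** Consider a path from $\mathrm{in}(a,c)$ to $\mathrm{out}(b,c')$. It passes through some $F_o$, then $P$, then some $F'_{o'}$. Write its entry and exit positions in these graphs as $(p_0,p_1)$, $(Lp_2,Lp_3)$ and $(p_4,p_5)$. Let $\phi_1,\phi_2,\phi_3\in\{0,1\}$ indicate which of the three corresponding tests fail.

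Set $e_j=p_j-m_j$. Then $e_0=e_5=0$, and $e_1,e_4$ are integer vectors. The fractional parts of $e_2$ and $e_3$ are $o/L$ and $o'/L$, and their coordinates lie in $[0,1/4)$.

All rounding is upward, so the induction hypothesis gives
$$5c'\ge5c+\sum_{j=1}^5\|p_j-p_{j-1}\|^2+\phi_1+\phi_3+\frac{\phi_2-E}{L^2}.$$
Since $p_j-p_{j-1}=v+(e_j-e_{j-1})$, and the differences $e_j-e_{j-1}$ sum to zero, this becomes
$$5\big(c'-c-\|v\|^2\big)\ \ge\ \sum_{j=1}^5\|e_j-e_{j-1}\|^2+\phi_1+\phi_3+\frac{\phi_2-E}{L^2}.\tag{6}$$
Recall that $E/L^2<1/4$. There are three cases.

- Some $e_j$ has a nonzero integer part. Then two consecutive integer parts differ, so the sum in (6) is at least $(3/4)^2$. The right side is positive.
- All integer parts vanish, and $\phi_1+\phi_3\ge1$. The right side is again positive.
- All integer parts vanish, and $\phi_1=\phi_3=0$. The path then uses the two selector tests of $(a,b)$, so $(o,o')=\operatorname{val}(Z_{ab}^*)$. By (5), the sum in (6) equals $E/L^2$, and the right side equals $\phi_2/L^2$. Moreover, $\phi_2=1$ exactly when the test of $(a,b)$ fails.

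So the integer $c'-c-\|v\|^2$ is always nonnegative, and it is positive when the test fails. ∎

Taking $Q=R=1$ leaves one entry and one exit, and gives what we need.

**Corollary 4.2.** A test of height $h$ can be encoded by a shared DAG on at most $N_0\Lambda^h$ nodes, in which a fixed source reaches a fixed sink if and only if the test passes.

## 5 The Lower Bound for Minimum $s,t$-Cut

Simulating a dense directed graph on $N$ nodes by an undirected graph adds about $N^2$ to the cut value. This limits us to $N\approx\sqrt w$. However, directed graphs placed in series pay this amount only once, so we can use all $n$ nodes.

**Lemma 5.1.** Let $D_1,\ldots,D_T$ be shared DAGs on $N\ge2$ nodes, each with a source and a sink. Without communicating, the players can produce disjoint edge sets that form an undirected graph $G$ with
$$\lambda_G(s,t)=\binom N2+2\cdot\mathbf 1[\text{the source reaches the sink in every }D_i].$$
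The graph has at most $11TN+2$ nodes and $O(TN^2)$ edges. It can be made simple by adding $10N^2$ nodes.

*Proof.* Number the nodes of each $D_i$ in topological order, and create a copy $u_i$ of each node $u$. Add cliques $C_0,\ldots,C_T$ with $5N$ nodes each. In each $C_i$, name $N$ of the nodes $C_i(1),\ldots,C_i(N)$.

For each $i$ and each pair $u<v$, the owner of the pair adds unit edges as follows.

- If $(u,v)$ is an arc of $D_i$, add $\{u_i,v_i\}$, $\{C_{i-1}(u),v_i\}$ and $\{u_i,C_i(v)\}$.
- Otherwise, add $\{C_{i-1}(u),C_i(v)\}$.

Join the source of $D_i$ to two unnamed nodes of $C_{i-1}$, and its sink to two unnamed nodes of $C_i$, by unit edges. Finally, join $s$ to every node of $C_0$, and $t$ to every node of $C_T$, by edges of weight $N$. Alice adds all the public edges. No edge is added twice.

To make the graph simple, replace each edge of weight $N$ by $N$ paths of length two. This preserves $\lambda(s,t)$, so we analyze the weighted version.

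A minimum cut splits no clique. Indeed, each clique node has weight at most $2N$ to the outside. If the smaller part of a split clique has $j$ nodes, then moving it across saves at least $5Nj/2$ and costs at most $2Nj$.

Suppose a cut $S$ contains $C_{i-1}$ and avoids $C_i$. Each pair $u<v$ contributes $1$ to the cut, except that an arc with $u_i\in S$ and $v_i\notin S$ contributes $3$. The source of $D_i$ contributes $2$ if it is outside $S$, and the sink contributes $2$ if it is inside. So the cut has value at least $\binom N2$, and at least $\binom N2+2$ if the source reaches the sink.

These bounds are attained. Put $s$, the cliques $C_0,\ldots,C_{i-1}$ and the copies of $D_1,\ldots,D_{i-1}$ in $S$. This cut has value $\binom N2+2$. If the sink of $D_i$ is unreachable, also put in $S$ all nodes reachable from its source, which lowers the value to $\binom N2$.

Separating $s$ from $C_0$, or $t$ from $C_T$, costs $5N^2>\binom N2+2$. Hence the side of $s$ in a minimum cut contains $C_{i-1}$ and avoids $C_i$ for some $i$, and the lemma follows. ∎

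*Proof of Theorem 1.4.* Set $d=\lceil12/\varepsilon\rceil$, $M=(20d)^{d+2}$ and $\eta=1/d$. Then $\Lambda=(20dM)^{d+2}=M^{d+3}$, and
$$K^{1-\eta}/2\ \ge\ M^{(2d-3)(1-1/d)-1}\ \ge\ M^{2d-6}\ \ge\ \Lambda^{2-\varepsilon}.\tag{7}$$
These constants depend only on $\varepsilon$. Define
$$\gamma=\frac1{48d^2\ln\Lambda}\le\frac\varepsilon8,\qquad c=\frac{32(d+2)}\varepsilon.$$

Let $N=\lfloor\sqrt w/20\rfloor$ and $T=\lfloor n/(20N)\rfloor\ge n/(2\sqrt w)$. Take $B$ from Theorem 3.4 with $m=n^4$, so that $N_0=O_\varepsilon((\log n)^{d+2})$. Let $h$ be the largest integer with $N_0\Lambda^h\le N$. Since $w\ge(\log n)^c$, for large $n$ we have
$$\Lambda^h\ge w^{1/2-\varepsilon/16}.\tag{8}$$
The input of $\mathsf{Addr}_{h,T}$ has $T\kappa(K+1)^h\le\kappa nw\le n^4$ bits, and we pad it to exactly $m$ bits.

Encode each of the $T$ shared instances by Corollary 4.2, padded to $N$ nodes, and apply Lemma 5.1. The resulting graph has $O(n\sqrt w)$ edges and at most $11n/20+2$ nodes. If $w\le n$, making it simple adds at most $n/40$ nodes. Pad it to $n$ nodes with isolated nodes. The value $\lambda(s,t)$ is at most $\binom N2+2\le w$, and it determines the answer to $\mathsf{Addr}_{h,T}$.

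Consider a protocol that computes this value in at most $2w^\gamma$ rounds. By (8), $\Lambda^h\ge w^{1/4}$, and so
$$e^{\eta^2h/6}=(\Lambda^h)^{1/(6d^2\ln\Lambda)}\ge w^{2\gamma}>2w^\gamma.$$
Thus Lemma 3.1 applies to the query algorithm obtained from Theorem 3.4. By (7) and (8), its number of queries is at least
$$\frac T{100}\,\Lambda^{(2-\varepsilon)h}\ \ge\ \frac1{200}\,nw^{1/2-5\varepsilon/8}.$$
For large $n$, the protocol therefore sends at least $nw^{1/2-3\varepsilon/4}$ bits.

Finally, take a streaming algorithm with $p\le w^\gamma$ passes and $S$ bits, and run it on Alice's edges followed by Bob's. Passing its memory back and forth gives a protocol with $2p$ rounds and at most $2pS$ bits. Hence $S\ge\frac12nw^{1/2-3\varepsilon/4-\gamma}\ge nw^{1/2-\varepsilon}$. ∎

*Proof of Corollary 1.6.* The players simulate a round of cut queries in two messages, by exchanging their contributions to each queried cut. This costs $O(\log n)$ bits per query. Now apply the communication bound above with $w=n$. ∎

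## 6 Conclusions

The bound $n\sqrt w$ first arose as the size of a sparsifier for one family of cuts in simple graphs. We have shown that, up to lower-order factors, it is the multi-pass space complexity of finding minimum $s,t$-cuts of value at most $w$. The exponent is the same for one pair and for all pairs, for simple and for weighted graphs, and for randomized and deterministic algorithms.

We have not optimized running time, and Step 1 of our algorithm uses exhaustive search as written. The main remaining questions concern the number of passes. For weighted graphs, we do not know whether a constant number of passes suffices with $\tilde O(n\sqrt w)$ bits. At the other end, our proof gives only $\gamma=\Omega(\varepsilon^4/\log(1/\varepsilon))$. With $\tilde O(n)$ space, minimum $s,t$-cut in simple graphs needs polynomially many passes, but the right exponent is open.
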